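\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\pp}{\mathbb P}
\newcommand{\G}{\mathbf G}
\newcommand{\HH}{\mathbf H}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Tr}{Tr}

\title{Pluricanonical embeddings of compact Shimura varieties}
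\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that there is an absolute constant $m_0$ such that, for $m\ge m_0$, the $m$-canonical map of every compact Shimura variety of neat level is an embedding. The constant does not depend on the dimension, the rank, the type or the level. Moreover, every point of such a variety is a log canonical center of a divisor numerically equivalent to a fixed multiple of the canonical class.
\end{abstract}

\section{Introduction}

We study the pluricanonical maps of compact quotients $X=\Gamma\backslash\Omega$ of bounded symmetric domains. Sections of $mK_X$ are automorphic forms, so we are asking which weights suffice to embed $X$. By a \emph{Shimura variety} we always mean a compact quotient by a neat arithmetic group; see Section~\ref{prelim} for the definition. Principal congruence subgroups of level at least three are neat, but no congruence condition is imposed. Our main result is the following.

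\begin{thm}\label{first}
There is an integer $m_0$ such that, for every Shimura variety $X$ and every $m\ge m_0$, the $m$-canonical map
\[
\varphi_{|mK_X|}\colon X\to\pp\bigl(H^0(X,mK_X)\bigr)
\]
is an embedding. One can take $m_0=10^{15}$.
\end{thm}

For surfaces much sharper results are known. Di Brino and Di Cerbo \cite{DD} proved that $2K_X$ is very ample on Keum's fake projective planes, and their result was extended to further planes by Catanese and Keum \cite{CK}. General two-dimensional ball quotients are studied by Yeung in \cite{Ye2}. In higher dimension, the theorems of Hwang--To \cite{HT}, Yeung \cite{Ye1} and Di Cerbo--Di Cerbo \cite{DC} give very ampleness of a small multiple of $K_X$, but only for large injectivity radius or after an \'etale cover.

On a given $n$-fold with ample canonical bundle, the available bounds come from Fujita's conjecture. After the work of Angehrn--Siu \cite{AS}, Han \cite{Han} and many others, the recent solution of the freeness conjecture \cite{OAI} shows that $(n+2)K_X$ is free. Castelnuovo--Mumford regularity then gives an embedding for $m$ of order $n^2$. In this generality the bound has to grow with $n$: for a double cover of $\pp^n$ branched in degree $2n+4$, the map $\varphi_{|mK_X|}$ is not injective if $m\le n+1$. Theorem~\ref{first} says that Shimura varieties behave instead like abelian varieties, for which the bound in Lefschetz's theorem is independent of the dimension.

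We deduce Theorem~\ref{first} from the following statement on singularities of divisors.

\begin{thm}\label{second}
There is a constant $\tau$ with the following property. For every point $x$ of a Shimura variety $X$, there is an effective $\Q$-divisor $\Delta\equiv\tau K_X$ such that $(X,\Delta)$ is log canonical at $x$ and $\{x\}$ is a log canonical center.
\end{thm}

A more precise form is Theorem~\ref{cutall} in Section~\ref{embed}. As usual, we cut down a log canonical center in several steps. The number of steps is unbounded, and the problem is to make their costs add up to a convergent series.

Each step uses the variational method of \cite{OAI}. We take from that paper the minimization of an exponential sum of vanishing orders, the semicontinuity argument with flags, and the first variation along the center, although we do not use its main theorem. We add a comparison with the sections of an auxiliary \emph{vector bundle}, in which the loss depends only on the mean curvature of the bundle (Proposition~\ref{var}). The tautological bundles of a classical domain have mean curvature at most one, whatever the dimension. Combining this with the Ax--Schanuel theorem of Mok--Pila--Tsimerman \cite{MPT}, we show that a cut of bounded cost moves the center into a totally geodesic subvariety on which the remaining cuts are cheaper by a definite factor. Finally, points and tangent vectors are separated by taking traces of products of sections from an \'etale cover, in the spirit of Lefschetz's proof and of Koll\'ar's use of Poincar\'e series \cite{Kol}.

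\section{Preliminaries}\label{prelim}

Here we fix the notation for Shimura varieties and for log canonical centers. We work over $\C$. Subvarieties are irreducible, and $V^\nu$ is the normalization of $V$. For $\Q$-divisors, $M\le M'$ means that $M'-M$ is nef. For multiplier ideals and vanishing theorems we refer to \cite{Laz}.

\begin{defn}
Let $\G$ be an adjoint semisimple $\Q$-group without compact $\Q$-factors, whose symmetric space $\Omega$ is Hermitian. Let $\Gamma\subset\G(\Q)\cap\G(\R)^+$ be a cocompact arithmetic subgroup. Assume that $\Gamma$ is \emph{neat}, that is, the eigenvalues of each element of $\Gamma$ on $\operatorname{Lie}\G$ generate a torsion free group. We call $S=\Gamma\backslash\Omega$ a \emph{Shimura variety}. It is \emph{simple} if $\G$ is $\Q$-simple.
\end{defn}

Write $\Omega=\prod\Omega_i$ with $\Omega_i$ irreducible. Then $K_S=\sum K_i$ for nef line bundles $K_i$, and $c_1(K_S)$ is represented by an invariant K\"ahler form $\omega_S$.

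Let $V\subset S$ be a subvariety of positive dimension. Let $\HH$ be the identity component of the Zariski closure of the image of $\pi_1(V^\nu)$ in $\G$. By \cite{An,Mo}, the group $\HH$ is semisimple, and the smallest weakly special subvariety containing $V$ is the image of a holomorphic totally geodesic immersion
\[
\iota\colon S'=(\Gamma\cap\HH(\Q))\backslash\Omega'\to S,
\]
where $\Omega'$ is the symmetric space of $\HH$. We call $S'$ the \emph{hull} of $V$. Let $\HH_\alpha$ be the $\Q$-simple factors of $\HH^{\rm ad}$. The image of $\Gamma\cap\HH(\Q)$ in $\HH_\alpha$ is neat and arithmetic. We thus get simple Shimura varieties $S_\alpha$, the \emph{factors} of $S'$, and a finite \'etale map $(p_\alpha)\colon S'\to\prod S_\alpha$.

\begin{lem}\label{hull}
In this situation the following hold.
\begin{enumerate}
\item Every morphism from a normal variety $Y$ to $S$ with image in $V$ lifts to $S'$.
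\item The image $V_\alpha\subset S_\alpha$ of $V^\nu$ lies in no proper weakly special subvariety.
\item We have $\iota^*K_S\equiv\sum c_\alpha p_\alpha^*K_{S_\alpha}$ with rational numbers $c_\alpha\ge1$.
\end{enumerate}
\end{lem}
\begin{proof}
The universal cover of $Y$ maps into a $\Gamma$-translate of $\Omega'$, which we may take to be $\Omega'$. Only finitely many translates contain its image, and $\Gamma\cap\HH(\Q)$ has finite index in the stabilizer of $\Omega'$. Hence each $\gamma$ in the image of $\pi_1(Y)$ has a power in $\HH$. By neatness the Zariski closure of $\langle\gamma\rangle$ is connected, so $\gamma\in\HH$. This proves (1). Part (2) holds because the monodromy of $V_\alpha$ is Zariski dense in $\HH_\alpha$.

For (3), let $\fh$ be a simple factor of $\operatorname{Lie}\HH_\C$. The Killing form of $\operatorname{Lie}\G_\C$ restricts to $c$ times that of $\fh$, for a rational $c\ge1$. Galois conjugate factors give the same $c$, so $c$ depends only on $\alpha$. The forms $\omega_S$ and $\omega_{S_\alpha}$ are given by the Killing forms, and (3) follows.
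\end{proof}

We call $c_\alpha$ the \emph{index} of the factor $S_\alpha$.

\begin{defn}
A simple Shimura variety is \emph{classical of size $N$} if $N\ge50$ and the simple factors of $\operatorname{Lie}\G_\C$ are isomorphic to $\mathfrak{sl}_N$, $\mathfrak{sp}_N$ or $\mathfrak{so}_N$.
\end{defn}

In this case each compact dual $\check\Omega_i$ is a variety of subspaces $\mathcal S\subset\C^N$. The \emph{tautological bundles} $E$ on $\Omega_i\subset\check\Omega_i$ are listed below, with the numbers $\kappa$ such that $K_i\equiv\kappa\,c_1(E)$.
\[
\begin{array}{l|c|c|c}
\check\Omega_i&\dim\Omega_i&E&\kappa\\ \hline
\text{Grassmannian of $a$-planes}&a(N-a)&\mathcal S\text{ and }(\C^N/\mathcal S)^\vee&N\\
\text{Lagrangian Grassmannian, }N=2l&l(l+1)/2&\mathcal S&l+1\\
\text{orthogonal Grassmannian, }N=2l&l(l-1)/2&\mathcal S&l-1\\
\text{quadric}&N-2&\mathcal S&N-2
\end{array}
\]
With its invariant metric, $E$ is Griffiths semipositive. The isotropy group acts irreducibly on its fiber, so the trace of its curvature with respect to $\omega_S$ is a scalar. This \emph{mean curvature} equals
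\begin{equation}\label{mean}
\frac{\dim\Omega_i}{\kappa\rk E}\le1 .
\end{equation}
The bundle $E$ is equivariant only for a central extension of $\Gamma$. Still, the bundle $\pp(E)$ of one-dimensional quotients descends to $S$, and so does $\Sym^aE$ when $\ell$ divides $a$, where $\ell=N$ for $\mathfrak{sl}_N$ and $\ell=2$ otherwise. We therefore have a nef rational class $\xi=c_1(\mathcal O(1))$ on $\pp(E)$. We write $s_j(E)$ for the direct image of $\xi^{\rk E-1+j}$ on $S$.

We now turn to log canonical (lc) centers. Fix a smooth projective variety $X$ with $K_X$ ample, and a point $x\in X$. Let $\Delta$ be an effective $\Q$-divisor defined near $x$ such that $(X,\Delta)$ is lc at $x$. Let $Z\subset X$ be the closure of its minimal lc center at $x$, with $Z=X$ if the pair is klt at $x$. We refer to $Z$, together with $\Delta$, as a \emph{center}. It is normal at $x$. We use inversion of adjunction in the following form.

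\begin{lem}[Fujino--Hashizume \cite{FH}]\label{adj}
There are a resolution $\widetilde Z\to Z$, a $\Q$-divisor $\Delta_{\widetilde Z}$ with simple normal crossing support, and a neighborhood $X^\circ$ of $x$, with the following properties. The coefficients of $\Delta_{\widetilde Z}$ over $X^\circ$ are less than one. Let $A$ be the log discrepancy function of $(\widetilde Z,\Delta_{\widetilde Z})$, let $y\in Z\cap X^\circ$, and let $G$ be an effective $\R$-divisor near $y$ whose support does not contain $Z$. Then $(X,\Delta+G)$ is lc at $y$ if and only if $A(w)\ge w(G|_Z)$ for all divisorial valuations $w$ of $\C(Z)$ whose center on $Z$ contains $y$.
\end{lem}

Here $\Delta_{\widetilde Z}$ is the discriminant part in the adjunction formula of \cite{FH}, on a model to which the moduli part descends. It need not be effective. By its definition through thresholds, adding $G$ to $\Delta$ adds the pullback of $G|_Z$ to $\Delta_{\widetilde Z}$. Taking general members gives the same statement for ideals.

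Let $D$ be an effective $\Q$-Cartier $\Q$-divisor on $Z^\nu$, and let $\widetilde D$ be an effective $\Q$-divisor near $x$ in $X$ which restricts to $D$. Suppose that $(X,\Delta+\widetilde D)$ is lc at $x$, with minimal center $Z'\subset Z$. We then say that $D$ \emph{cuts} $Z$ to $Z'$. By Lemma~\ref{adj}, thresholds at $x$ with respect to $\Delta+\widetilde D$ do not depend on the lift $\widetilde D$. Neither does $Z'$, since a proper subvariety of $Z$ contains $Z'$ exactly when its ideal has threshold zero.

\begin{defn}
Let $M$ be a nef $\Q$-Cartier class on $Z^\nu$. We say that $Z$ \emph{can be cut at cost $M$} to a center with a given property if, for every rational $\epsilon>0$, some $D\equiv M+\epsilon K_X|_{Z^\nu}$ cuts $Z$ to a center with that property.
\end{defn}

A cost $M$ may be replaced by any $M'\ge M$, by adding an ample divisor which misses $x$. Costs can also be added.

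\begin{lem}\label{add}
Let $M,M'$ be nef on $Z^\nu$. Suppose that $Z$ can be cut at cost $M$ to a center $Z'$, which in turn can be cut at cost $M'|_{Z'^\nu}$ to a center with property $\mathcal P$. Then $Z$ can be cut at cost $M+M'$ to a center with property $\mathcal P$.
\end{lem}
\begin{proof}
Since $Z$ is normal at $x$, the subvariety $Z'$ has a strict transform $\widehat Z\subset Z^\nu$, which is normal at $x$. Let $D'\equiv M'+\epsilon K_X$ be the second cutting divisor, on $Z'^\nu$. For $k$ sufficiently divisible, the ample bundle $k(M'+2\epsilon K_X-D')$ has a section which lies in the conductor of $\widehat Z$ and does not vanish at $x$. Its product with the equation of $kD'$ descends to $\widehat Z$, and then extends to $Z^\nu$ by Serre vanishing. This gives $D''\equiv M'+2\epsilon K_X$ on $Z^\nu$ which restricts to $D'$ near $x$. Add $D''$ to the first cutting divisor.
\end{proof}

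Finally, we need a lower bound for Hilbert functions which is uniform in the subvariety.

\begin{lem}\label{hilb}
Let $H$ be very ample on a projective variety $Y$, and let $V\subset Y$ have dimension $d$ and degree $H^d\cdot V\ge\delta$. Then the image of $H^0(Y,kH)$ in $H^0(V,kH)$ has dimension at least $(\delta-o(1))k^d/d!$. The error term depends only on $k$, $d$ and $\delta$.
\end{lem}
\begin{proof}
A general projection maps $V$ birationally onto a hypersurface of the same degree in $\pp^{d+1}$. The dimension is therefore at least $\binom{k+d+1}{d+1}-\binom{k-\lceil\delta\rceil+d+1}{d+1}$.
\end{proof}

\section{Cutting down a log canonical center}\label{cutting}

In this section $S$ is any smooth projective variety, $L$ is an ample $\Q$-divisor on $S$, and $\omega\in c_1(L)$ is a K\"ahler form. We fix a center $Z$ and a morphism $f\colon Z^\nu\to S$ whose image $V$ has dimension $n\ge1$. The integer $m$ runs through the factorials.

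\begin{defn}
Let $\pi\colon P\to S$ be a projective fiber bundle whose fibers are products of projective spaces; we allow $P=S$. Let $B$ be an ample $\Q$-divisor on $P$, represented by a smooth semipositive form $\theta$ which is positive on the fibers. The restriction of $\theta$ to the $\theta$-orthogonal complement of the fibers is its \emph{horizontal part}. We say that $B$ is a \emph{test class with bound $b$} if the $\omega$-trace of the horizontal part on any $n$-dimensional subspace is at most $b$. We put $\mathcal E_m=\pi_*\mathcal O_P(mB)$.
\end{defn}

\begin{defn}
Let $V'\subset S$ be a subvariety and let $\C\subset\F\subset\C(V')$ be a field. A subspace $U\subset H^0(S,\mathcal E_m)$ is \emph{$\F$-rational on $V'$} if restriction to the generic point of $V'$ embeds $U$ into the $\F$-span of some basis of $\mathcal E_m\otimes\C(V')$.
\end{defn}

The goal of the section is the following statement.

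\begin{prop}\label{var}
For all large $m$ there is a subvariety $V_m\subset V$ such that:
\begin{enumerate}
\item $Z$ can be cut at cost $f^*L$ to a center which $f$ maps into $V_m$.
\item Let $B$ be a test class with bound $b$, and let $m$ be large in terms of $B$. If $\F\subset\C(V_m)$ has transcendence degree $d\ge1$ and $U$ is $\F$-rational on $V_m$, then
\[
\dim U\le 3\cdot6^d\,e^b\,m^d\rk\mathcal E_m .
\]
\end{enumerate}
\end{prop}

Neither $\dim V$ nor $\dim V_m$ occurs in this estimate. We first prove the inequality which produces the factor $e^b$. Fix a resolution $\widetilde V\to V$ and pull back $L$, $\omega$, $P$ and $B$ to it. Let $r$ be the relative dimension of $P$, and let $\beta$ be the degree of $B^r/r!$ on a fiber, so that $\rk\mathcal E_m\sim\beta m^r$.

\begin{lem}\label{volume}
Let $L'$ be a $\Q$-divisor on $\widetilde V$ represented by a K\"ahler form $\omega'\ge\omega$. Let $\fa\ne0$ be an ideal such that $\mathcal O(qL')\otimes\fa$ is globally generated, and let $qG$ be the divisor defined by $\fa$ on a log resolution. Then
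\[
\frac{(L'+B)^{n+r}-(L'+B-G)^{n+r}}{(n+r)!}\le e^b\beta\,\frac{L'^n-(L'-G)^n}{n!}.
\]
\end{lem}
\begin{proof}
The horizontal part of $\theta$ has $\omega'$-trace at most $b$ on $\widetilde V$. Since $\det(1+Q)\le e^{\operatorname{tr}Q}$ for semipositive $Q$, integration along the fibers gives the pointwise inequality
\begin{equation}\label{pointwise}
\pi_*\frac{(\omega'+\theta)^{n+r}}{(n+r)!}\le e^b\beta\,\frac{\omega'^n}{n!}.
\end{equation}

The generating sections define an $\omega'$-plurisubharmonic function $\psi$ with the singularities of $\fa^{1/q}$. Let $\varphi$ be the upper semicontinuous envelope of the $\omega'$-plurisubharmonic functions $u\le0$ with $u\le\psi+O(1)$, and put $C=\{\varphi=0\}$. By \cite[Theorems 2.3 and 3.8]{DDL}, the non-pluripolar Monge--Amp\`ere measure of $\varphi$ has the same mass as that of $\psi$, and is at most $\mathbf 1_C\,\omega'^n$. Hence
\[
(L'-G)^n\le\int_C\omega'^n .
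\]

The function $\varphi\circ\pi$ is $(\omega'+\theta)$-plurisubharmonic and nonpositive. By the main theorem of \cite{DT}, its non-pluripolar Monge--Amp\`ere measure agrees with $(\omega'+\theta)^{n+r}$ on its zero set $\pi^{-1}(C)$. On the resolution, its Lelong numbers along the components of $G$ are at least their coefficients. So its total mass is at most the volume of the nef class $L'+B-G$, see \cite{BEGZ}. Thus
\[
\int_{\pi^{-1}(C)}(\omega'+\theta)^{n+r}\le(L'+B-G)^{n+r}.
\]
It remains to integrate \eqref{pointwise} over the complement of $C$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{var}]
Take $\widetilde Z$, $X^\circ$ and $A$ as in Lemma~\ref{adj}. We may assume that $\widetilde Z$ maps to $\widetilde V$ and that $X^\circ$ is affine. A \emph{valuation through $y$} is a quasi-monomial valuation of $\C(Z)$, possibly trivial, whose center on $Z$ contains $y$. Put $R_m=H^0(\widetilde V,mL)$; its elements pull back to sections on $Z^\nu$. For a basis $\mathbf s=(s_i)$ of $R_m$ set
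\[
\Psi(v,\mathbf s)=A(v)+\log\sum_ie^{-v(s_i)/m}.
\]
For $y\in Z\cap X^\circ$, let $h(y)$ be the infimum of $\Psi$ over all bases and all valuations through $y$. Let $F^\lambda=\{v\ge\lambda\}$ denote the filtration defined by $v$. For fixed $v$, the sum is smallest when the basis is adapted to this filtration, and then it equals
\[
\Phi(v)=\sum_\lambda e^{-\lambda/m}\dim\gr^\lambda R_m=\int_0^\infty e^{-\lambda}\dim(R_m/F^{m\lambda})\,d\lambda .
\]

\emph{Step 1: the infimum $h(x)$ is attained.} Fix $\mathbf s$. Take a log resolution of $\Delta_{\widetilde Z}$, of the $\dv s_i$ and of the fiber over $x$, with components $G_j$. For $v$ through $x$ put $t_j=v(G_j)$. Then
\[
v(s_i)=\sum_j t_j\operatorname{ord}_{G_j}(s_i),\qquad A(v)\ge\sum_j t_jA(G_j),
\]
with equality for the monomial valuation of weights $t_j$. It therefore suffices to minimize over the cones of monomial valuations at the finitely many strata which meet the fiber over $x$. The divisors involved have $A(G_j)>0$, so the minimum exists. It depends only on the numerical data of the resolution. By generic smoothness and Noetherian induction, the variety of bases splits into finitely many pieces on which these data can be taken constant. Hence only finitely many minima occur.

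Fix a minimizing pair $(v,\mathbf s)$, where $v=v_m$ is monomial with weights $t_j>0$, $j\in J$, at a stratum $\widetilde W$ of such a resolution. Let $W\subset Z$ and $V_m\subset V$ be the images of $\widetilde W$.

\emph{Step 2: proof of (1).} Let $\lambda_i\ge0$ be rational and not all zero, and let $q$ be sufficiently divisible. Put $\fa=\sum_{\lambda_i>0}(s_i)^{q/\lambda_i}$. Lift the $s_i$ to functions on $X$, and compute thresholds with respect to $(X,\Delta)$. Lemma~\ref{adj} gives
\begin{equation}\label{lct}
q\lct_y(\fa)=\min\{A(u)\,:\,u\text{ passes through }y,\ u(s_i)\ge\lambda_i\text{ for all }i\}.
\end{equation}

Let $w$ be a valuation through $x$, suppose $\lambda_i\le v(s_i)+w(s_i)$ for all $i$, and put $c=\lct_x(\fa)$. The multiplier ideal of $(1-\epsilon)(\Delta+c\fa)$ is trivial at $x$. By the summation formula \cite[Corollary 2]{JM}, it is a sum of multiplier ideals of divisors
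\[
(1-\epsilon)\Bigl(\Delta+\sum a_i\dv s_i\Bigr),\qquad a_i\ge0,\quad\sum a_i\lambda_i=qc .
\]
One of these ideals is trivial at $x$. Letting $\epsilon\to0$, we find such $a_i$ with $\Delta+\sum a_i\dv s_i$ lc at $x$. Testing against $v$ and $w$ gives $qc\le A(v)+A(w)$. (This use of the summation formula follows Xu and Zhuang \cite{XZ}.) By \eqref{lct} and rational approximation we obtain
\[
h(x)\le A(v)+A(w)+\log\sum_ie^{-(v(s_i)+w(s_i))/m}.
\]
Replace $w$ by $tw$ and differentiate at $t=0$. With $p_i=e^{-v(s_i)/m}/\Phi(v)$ and $D=\frac1m\sum p_i\dv s_i$, we get $A(w)\ge w(D)$. Rescaling $v$ gives $A(v)=v(D)$, and so $A(G_j)=\operatorname{ord}_{G_j}(D)$ for $j\in J$.

These conditions, together with $p_i\ge0$ and $\sum p_i=1$, define a rational polytope. We may thus replace $D$ by a $\Q$-divisor $D\equiv f^*L$ which satisfies them. By Lemma~\ref{adj}, $D$ cuts $Z$ to a center. If $W\neq Z$, the ideal of $W$ has threshold zero, so this center lies in $W$. This proves (1).

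\emph{Step 3: $h(y)=h(x)$ for very general $y\in W$.} Since $v$ passes through $y$, we have $h(y)\le h(x)$. Suppose $h(y)<h(x)$. Then there are rational numbers $a>0$ and $\lambda_1\ge\lambda_2\ge\dots\ge0$ with
\[
a+\log\sum e^{-\lambda_i/m}<h(x),
\]
and a basis for which the minimum \eqref{lct} at $y$ is at most $a$. Since the $\lambda_i$ decrease, we may replace $(s_i)$ by $(s_1,\dots,s_i)$ in the definition of $\fa$. The ideal then depends only on a complete flag in $R_m$. By semicontinuity of thresholds \cite{DK}, the condition $q\lct_y(\fa)\le a$ is Zariski closed in the point and the flag. As the flag variety is proper, it projects to a closed subset of $Z\cap X^\circ$. This subset contains $y$, and it does not contain $x$ by the definition of $h(x)$. There are only countably many such subsets, and none contains $W\cap X^\circ$.

\emph{Step 4: the first variation.} Let $\F$ and $U$ be as in (2), and note that $\F\subset\C(\widetilde W)$. Initial forms with respect to $v$ are polynomials over $\C(\widetilde W)$ in local equations $z_j$ of the $G_j$. Let $\rho_\lambda$ be the dimension of the $\F$-span of $\gr^\lambda R_m$.

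Choose a very general point $\tilde y\in\widetilde W$, and a transcendence basis $u_1,\dots,u_d$ of $\F$ vanishing at $\tilde y$. Lift the $u_k$ so that the $z_j$ and the $u_k$ are part of a coordinate system at $\tilde y$. Let $v_t$ be the monomial valuation with weights $t_j$ on $z_j$ and $t$ on each $u_k$. For small $t>0$,
\[
A(v_t)=A(v)+td,\qquad v_t(s)=v(s)+t\,\mu(s),
\]
where $\mu(s)$ is the order in $u_1,\dots,u_d$ of the initial form of $s$. Choose a new basis $(s_i)$ adapted to $v$, and adapted to $\mu$ on each $\gr^\lambda R_m$. Define $p_i$ as before. By Step 3, this basis and $v$ minimize $\Psi$ at the image of $\tilde y$. Differentiating at $t=0$ gives $\sum p_i\mu(s_i)\le dm$. In particular, the indices with $\mu(s_i)\le2dm$ have total weight $\sum p_i$ at least $1/2$.

Choose $\rho_\lambda$ elements of $\gr^\lambda R_m$ which form a basis of its $\F$-span. The coefficients of any other element lie in $\F$. As $\tilde y$ is general, they are power series in $u_1,\dots,u_d$. Hence the subspace $\{\mu>2dm\}$ of $\gr^\lambda R_m$ has codimension at most $\rho_\lambda\binom{2dm+d}{d}$, and
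\[
\Phi(v)\le2\binom{2dm+d}{d}\sum_\lambda e^{-\lambda/m}\rho_\lambda .
\]

Filter $R'_m=H^0(\widetilde V,\mathcal E_m\otimes\mathcal O(mL))$ by the minimum of $v$ on the components of a section in a local frame. Define $\Phi'(v)$ from $R'_m$ as $\Phi(v)$ was defined from $R_m$. Take $\rho_\lambda$ sections of value $\lambda$ with $\F$-independent initial forms, and multiply them by a basis of $U$. Since $U$ is $\F$-rational, the products have $\C$-independent initial forms. So $\dim\gr^\lambda R'_m\ge\rho_\lambda\dim U$, and we conclude that
\begin{equation}\label{ratio}
\dim U\le2\binom{2dm+d}{d}\frac{\Phi'(v)}{\Phi(v)}.
\end{equation}

\emph{Step 5: bounds on $v_m$.} Below, the constants $C_k>0$ do not depend on $m$. Let $w$ be a divisorial valuation through $x$. The log discrepancy on $\widetilde V$ of the restriction of $w$ is at most $A_{\widetilde Z}(w)+w(g)$, where $g$ is a nonzero maximal minor of the differential of $\widetilde Z\to\widetilde V$. This is at most $C_1A(w)$, because the coefficients of $\Delta_{\widetilde Z}$ are less than one and $g$ has positive threshold. Hence
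\begin{equation}\label{izumi}
w(\mathcal J(\fa^c))\ge c\,w(\fa)-C_1A(w)
\end{equation}
for every nonzero ideal $\fa$ on $\widetilde V$ and every $c>0$. By continuity this holds for $w=v$ too. Divisors in $|mL|$ have multiplicity $O(m)$ at every point of $\widetilde V$, so \eqref{izumi} gives $v(s)\le C_2A(v)m$ for $0\ne s\in R_m$.

Fix a rational $\delta\in(0,1)$ with $C_2\delta\le1/2$. Multiply $R_{\delta m}$ by a section of $(1-\delta)mL$ on $S$ which does not vanish at $f(x)$. This gives a subspace of $R_m$ on whose nonzero elements $v\le A(v)m/2$. Hence $\Phi(v)\ge e^{-A(v)/2}\dim R_{\delta m}$. Comparison with the trivial valuation gives $A(v)+\log\Phi(v)\le\log\dim R_m$. Therefore
\begin{equation}\label{bounded}
A(v_m)\le C_3,\qquad\Phi(v_m)\ge C_4m^n .
\end{equation}

\emph{Step 6: comparison of $\Phi'$ with $\Phi$.} Fix $\epsilon>0$. We claim that, for all large $m$ and all $\lambda\ge0$,
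\begin{equation}\label{compare}
\dim R'_m/F^{m(\lambda-\epsilon)}\le e^b\beta m^r\dim R_m/F^{m\lambda}+\epsilon m^{n+r}.
\end{equation}
Fix a large divisible integer $q$, and write $m=kq$. If $F^{jq\lambda}R_{jq}=0$ for all $j\geq1$, the claim follows by integrating \eqref{pointwise}, which also holds for $\omega'=\omega$ by continuity. Otherwise, let $\fa$ be the asymptotic multiplier ideal of this graded linear series. We argue as in the uniform Fujita approximation of \cite{BJ}. Subadditivity gives $F^{m\lambda}R_m\subset H^0(\mathcal O(mL)\otimes\fa^k)$. By \eqref{izumi} and \eqref{bounded} we have $v(\fa)\ge q\lambda-C_1C_3\ge q(\lambda-\epsilon)$. By Nadel vanishing, $\mathcal O(qL+H)\otimes\fa$ is globally generated for a very ample $H$ which depends only on $\widetilde V$.

Put $L'=L+H/q$, and let $G$ be as in Lemma~\ref{volume}. Asymptotic Riemann--Roch for the nef class $L'-G$ gives
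\[
\dim R_m/F^{m\lambda}\ge\frac{L^n-(L'-G)^n}{n!}\,m^n-o(m^n).
\]
A section of $kH$ which does not vanish on the center of $v$ embeds $R'_m/F^{m(\lambda-\epsilon)}$ into the corresponding quotient of $H^0(\mathcal E_m\otimes\mathcal O(mL'))$. Sections vanishing along $mG$ are zero in that quotient. Hence
\[
\dim R'_m/F^{m(\lambda-\epsilon)}\le\frac{(L'+B)^{n+r}-(L'+B-G)^{n+r}}{(n+r)!}\,m^{n+r}+o(m^{n+r}).
\]
For fixed $q$, both error terms are uniform in $v$ and $\lambda$. Indeed, $\fa$ is generated by a subspace of the fixed space $H^0(qL+H)$, so the resolutions and the nef divisors on them form a bounded family. Since $L'^n-L^n=O(1/q)$, Lemma~\ref{volume} proves \eqref{compare}.

Integrate \eqref{compare} against $e^{-\lambda}d\lambda$ and use \eqref{bounded}. As $\epsilon$ is arbitrary, we get $\Phi'(v_m)\le(e^b+o(1))\rk\mathcal E_m\cdot\Phi(v_m)$. Since $(2d)^d/d!\le6^d$, part (2) now follows from \eqref{ratio}.
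\end{proof}

The simplest test classes already bound the degree of $V_m$.

\begin{cor}\label{degree}
For large $m$, if $d=\dim V_m\ge1$, then $L^d\cdot V_m\le(50n)^d$.
\end{cor}
\begin{proof}
Take $P=S$ and $B=\frac dnL$, a test class with bound $d$. Take $\F=\C(V_m)$, and let $U$ be a complement to the sections vanishing on $V_m$. If $L^d\cdot V_m>(50n)^d$, Lemma~\ref{hilb} gives $\dim U\ge(50^d-o(1))m^d$. This is impossible, since $3(6e)^d<50^d$.
\end{proof}

\section{Subvarieties of Shimura varieties}\label{subvar}

To apply Proposition~\ref{var} we need lower bounds for Segre numbers of tautological bundles. We first bound their denominators, and then show that they do not vanish.

\begin{lem}\label{integral}
Let $S$ be classical of size $N$ and let $V\subset S$ have dimension $d$. Let $Q$ be an integral polynomial of degree $d$ in the Chern classes of the tautological bundles. Then $2^dN\,(Q\cdot V)\in\Z$. In particular,
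\[
K_S^d\cdot V\ge\frac1N\Bigl(\frac N6\Bigr)^d .
\]
\end{lem}
\begin{proof}
For $\mathfrak{sp}_N$ and $\mathfrak{so}_N$, the virtual bundle $\Sym^2E-\Lambda^2E$ descends to $S$. Its rational Chern classes are $2^jc_j(E)$, so $2^dQ$ is integral.

For $\mathfrak{sl}_N$, the homomorphisms $\Gamma\to\mathrm{PGL}_N(\C)$ given by the factors of $\G_\C$ are Galois conjugate, up to automorphisms of $\mathrm{PGL}_N$. Hence they all lift to $\mathrm{SL}_N(\C)$ on a single extension of $\Gamma$ by $\mu_N$. Let $P\to S$ be the flat $\pp^{N-1}$-bundle given by the first of them. The group $\mu_N$ acts faithfully on $\mathcal O(1)$, so for each tautological $E$ some twist $E(u)$ descends to a vector bundle on $P$. Evaluating $Q$ on these twists gives an integral class $Q'$, congruent to $Q$ modulo $\zeta=c_1(\mathcal O(1))$. By flatness, $\zeta^N=0$ and $c_{N-1}(T_{P/S})=N\zeta^{N-1}$ in rational cohomology. Therefore
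\[
N\,(Q\cdot V)=Q'\cdot c_{N-1}(T_{P/S})\cdot P|_V\in\Z .
\]
For the last claim, choose one tautological bundle $E_i$ on each $\Omega_i$. The class $\sum c_1(E_i)$ is ample, and $K_S\ge\frac N3\sum c_1(E_i)$.
\end{proof}

We use the Ax--Schanuel theorem \cite[Theorem 1.1]{MPT} in the following form. Let $V\subset S$ and $Y\subset\check\Omega$ be algebraic subvarieties of complementary dimensions, and let $\widehat V\subset\Omega$ be the preimage of $V$. Then every positive-dimensional component of $Y\cap\widehat V$ maps into a proper weakly special subvariety of $S$. The next lemma is a variant of a known application of this theorem; compare \cite[Section 3]{GMST}.

\begin{lem}\label{positive}
Let $S$ be classical, and let $V\subset S$ be a $d$-dimensional subvariety which lies in no proper weakly special subvariety. Let $E_j$ be tautological bundles, and let $\sum d_j=d$. If $\prod s_{d_j}(E_j^\vee)\ne0$ in $H^{2d}(\check\Omega,\Q)$, then $\prod s_{d_j}(E_j)\cdot V>0$.
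\end{lem}
\begin{proof}
Let $Y\subset\check\Omega$ be a Schubert variety of codimension $d$. Average its current of integration over the compact form of $\G(\C)$. This gives a smooth invariant form representing $[Y]$. Let $\eta_Y$ be the invariant form on $\Omega$ with the same value at the base point. It is nonnegative on every complex $d$-plane. Since $Y$ is stable under a Borel subgroup, every $\G(\C)$-translate of $Y$ is a translate by the compact form. So $\eta_Y$ is positive on each $d$-plane which is transverse to some translate of $Y_{\rm reg}$.

The bundles $E_j^\vee$ are globally generated on $\check\Omega$, so $\prod s_{d_j}(E_j^\vee)=\sum a_Y[Y]$ with $a_Y\ge0$ not all zero. By Hirzebruch proportionality, $\sum a_Y\eta_Y$ represents $\prod s_{d_j}(E_j)$ on $S$. It thus suffices to show that $\int_V\eta_Y>0$ for all $Y$.

Suppose that the integral vanishes. Then no translate of $Y_{\rm reg}$ meets $\widehat V_{\rm reg}$ transversely at any point. The manifold
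\[
\{(z,g)\in\widehat V_{\rm reg}\times\G(\C)\,:\,z\in gY_{\rm reg}\}
\]
has the same dimension as $\G(\C)$, and its projection to $\G(\C)$ is nowhere \'etale. Hence no fiber has an isolated point. By Ax--Schanuel, every smooth point of $V$ lies on a proper weakly special subvariety of positive dimension. The monodromy group of such a subvariety is normal in its Mumford--Tate group \cite{An}. As $\G$ is $\Q$-simple, the subvariety lies in a proper special subvariety. There are only countably many of those, so one of them contains $V$, a contradiction.
\end{proof}

The next proposition describes the factors of small index.

\begin{prop}\label{small}
Let $S$ be classical of size $N\ge100$. Let $S_\alpha$ be a factor of the hull of a subvariety $V\subset S$, with $c_\alpha<3/2$. Then $S_\alpha$ is classical of size $N'$, where $N/2<N'\le N$.

Suppose moreover that $d=\dim V_\alpha\ge N$. Then there are tautological bundles $E_1,\dots,E_k$ of $S$, tautological bundles $E'_1,\dots,E'_k$ of $S_\alpha$, and integers $1\le d_j\le N$ with sum $d$, such that:
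\begin{enumerate}
\item $E_j|_{\Omega'}=E'_j\oplus E''_j$ as homogeneous bundles;
\item $kN\le9d$;
\item $\prod s_{d_j}(E'_j)\cdot V_\alpha\ge 1/(2^dN)$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\fh$ be a simple factor of $\operatorname{Lie}\HH_{\alpha,\C}$ which corresponds to a factor of $\Omega'$. Each nonzero projection of $\fh$ to a simple factor of $\operatorname{Lie}\G_\C$ contributes at least one to $c_\alpha$. So $\fh$ lies in a single factor $\fg$. The Killing form of $\fg$ is $2N$, $N+2$ or $N-2$ times the trace form of $\C^N$, for $\fg=\mathfrak{sl}_N$, $\mathfrak{sp}_N$ or $\mathfrak{so}_N$ respectively. The Dynkin index of $\C^N$ as an $\fh$-module is a positive integer. Hence $c_\alpha\ge(N-2)/(2h^\vee)$, where $h^\vee$ is the dual Coxeter number of $\fh$.

It follows that $h^\vee>(N-2)/3>32$. So $\fh$ is classical, and its defining representation has dimension $N'\ge h^\vee>N/4$. Apart from this representation and its dual, all nontrivial irreducible representations of $\fh$ have dimension greater than $N$. Thus $\C^N$ is the sum of a trivial module and $a\ge1$ copies of $\C^{N'}$ or its dual, with $aN'\le N$. There are three cases to exclude.
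\begin{itemize}
\item If $\fh$ is of type $\mathfrak{sl}$ and $\fg$ is not, then $a\ge2$ and $c_\alpha\ge2(N-2)/N$.
\item If $\fg$ is of type $\mathfrak{sl}$ and $\fh$ is not, then $c_\alpha\ge2N/(N+2)$.
\item In the other cases, $a\ge2$ implies $c_\alpha\ge4(N-2)/(N+4)$.
\end{itemize}
All these bounds exceed $3/2$. Hence $a=1$, the algebras $\fh$ and $\fg$ are of the same type, and $c_\alpha<3/2$ gives $N'>N/2$.

The other simple factors of $\operatorname{Lie}\HH_\C$ act trivially on the summand $\C^{N'}$. The Hodge cocharacter at a point of $\Omega'$ normalizes $\fh$, so it preserves $\C^{N'}$ and its complement, and it grades $\C^{N'}$ nontrivially. Therefore the factors of $\Omega'$ and $\Omega$ attached to $\fh$ and $\fg$ belong to the same row of the table in Section~\ref{prelim}. Moreover, each tautological bundle of the former is a direct summand of one of the latter. This gives (1) for any choice of the $E_j'$.

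On each compact dual $\check\Omega_i'$ belonging to $S_\alpha$, Pieri's rule gives a nonzero product of classes $s_j=s_j(E'^\vee)$ of top degree:
\begin{itemize}
\item $s_{N'-a}^{\,a}$ for a Grassmannian, where $E'$ is chosen to have rank $a\le N'/2$;
\item $s_ls_{l-1}\cdots s_1$ for the Lagrangian Grassmannian, where $N'=2l$;
\item $s_{l-1}\cdots s_1$ for the orthogonal Grassmannian, where $N'=2l$;
\item $s_{N'-2}$ for the quadric.
\end{itemize}
In each product the degrees do not increase, and their average is at least $N'/4\ge N/8$. Concatenate these products and truncate at total degree $d$, lowering the degree of the last class if necessary. The result is still nonzero by Pieri's rule, and it has $k$ factors with $(k-1)N\le8d$. This gives (2). Part (3) follows from Lemmas~\ref{hull}(2), \ref{positive} and~\ref{integral}.
\end{proof}

\section{Pluricanonical maps of Shimura varieties}\label{embed}

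We now combine the last two sections. Until the proof of Theorem~\ref{second}, $Z$ is a center, $S$ is a simple Shimura variety, and $f\colon Z^\nu\to S$ is a nonconstant morphism. We set $T=10^{14}$. We begin with two cases in which $Z$ can be cut into a fiber of $f$ directly.

\begin{lem}\label{lowdim}
If $S$ is classical of size $N$ and $\dim f(Z^\nu)\le2N$, then $Z$ can be cut at cost $10^4f^*K_S$ to a center on which $f$ is constant.
\end{lem}
\begin{proof}
Suppose that the image of the current center has dimension less than $2^{j+1}$. Apply Proposition~\ref{var} with $L=t_jK_S$, where $t_j$ is a rational number slightly larger than $600\cdot2^jN^{2^{-j}-1}$. If $d=\dim V_m\ge2^j$, Lemma~\ref{integral} gives $(L^d\cdot V_m)^{1/d}\ge50\cdot2^{j+1}$, against Corollary~\ref{degree}. So the dimension drops below $2^j$.

By Lemma~\ref{add}, it remains to sum $2^jN^{2^{-j}-1}$ over $1\le2^j\le2N$. The term $j=0$ equals $1$. The terms with $2\le2^j\le\log_2N$ add up to at most $2\log_2N/\sqrt N<3$, and the others to at most $8$. Finally $600\cdot12<10^4$.
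\end{proof}

\begin{lem}\label{boundedtype}
If $S$ is not classical of size at least $100$, then $Z$ can be cut at cost $Tf^*K_S$ to a center on which $f$ is constant.
\end{lem}
\begin{proof}
Every $\Omega_i$ has dimension at most $n_0=2500$. Apply Proposition~\ref{var} with $L=TK_S$ and $\omega=T\omega_S$, and suppose $d=\dim V_m\ge1$. There are a set $I$ and integers $1\le d_i\le n_0$, with sum $d$, such that $\prod_{i\in I}K_i^{d_i}\cdot V_m\ge1$. The class
\[
B=\frac T{n_0}\sum_{i\in I}K_i+\frac{K_S}{\dim S}
\]
is one of finitely many test classes on $P=S$, and it has bound $d+1$. We have $B^d\cdot V_m\ge d!\,(T/n_0^2)^d$. Taking $\F=\C(V_m)$ and using Lemma~\ref{hilb}, we get $(T/n_0^2)^d\le3\cdot6^de^{d+1}+o(1)$. This is false for large $m$, so $V_m$ is a point.
\end{proof}

The remaining case is the one where vector bundles are needed.

\begin{prop}\label{key}
Let $S$ be classical of size $N\ge100$. Then $Z$ can be cut at cost $Tf^*K_S$ to a center which $f$ maps into a subvariety $V'$ with the following property. Either $V'$ is a point, or every factor $S_\alpha$ of its hull satisfies $c_\alpha\ge3/2$ or $\dim V'_\alpha<N$.
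\end{prop}
\begin{proof}
Apply Proposition~\ref{var} with $L=TK_S$ and $\omega=T\omega_S$. Suppose that, for all large $m$, the hull $S'$ of $V_m$ has a factor $S_\alpha$ with $c_\alpha<3/2$ in which the image $V_\alpha$ of $V_m^\nu$ has dimension $d\ge N$. Take $E_j=E'_j\oplus E''_j$ and $d_j$ from Proposition~\ref{small}, and let $r_j=r'_j+r''_j$ be the ranks. After passing to a subsequence, these integers and the list $E_1,\dots,E_k$ do not depend on $m$. The varieties $S'$ and $S_\alpha$ may still vary.

Put $\sigma=TN$ and $\delta=1/\dim S$. On $P=\pp(E_1)\times_S\dots\times_S\pp(E_k)$ consider
\[
B=\sigma\sum\xi_j+\delta K_S,\qquad\text{so that}\qquad\mathcal E_m=\bigotimes_j\Sym^{\sigma m}E_j\otimes\mathcal O(\delta mK_S).
\]
By \eqref{mean}, $B$ is a test class with bound $k\sigma/T+1\le9d+1$. We construct a large subspace $U$ which is $\F$-rational on $V_m$, for $\F=\C(V_\alpha)$.

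Let $\ell\le N$ be the integer attached to $S_\alpha$ in Section~\ref{prelim}. Let $a=(a_j)$ run through the tuples of multiples of $\ell$ with $\sigma m/2\le a_j\le\sigma m$. Set
\[
\mathcal A_a=\bigotimes_j\Sym^{a_j}E'_j\ \text{ on }S_\alpha,\qquad
\mathcal B_a=\bigotimes_j\Sym^{\sigma m-a_j}E''_j\ \text{ on }S'.
\]
Then $\bigoplus_ap_\alpha^*\mathcal A_a\otimes\mathcal B_a$ is a direct summand of $\iota^*\bigotimes_j\Sym^{\sigma m}E_j$.

We record some bounds which are uniform in $m$. All the bundles $E'_j$ and $E''_j$ are nef. Moreover $c_1(E'_j)\le K_{S_\alpha}$, $c_1(E''_j)\le\iota^*K_S$ and $K_{S'}\le\iota^*K_S$. Apply the Angehrn--Siu theorem, Kodaira vanishing on products of projective bundles, and Castelnuovo--Mumford regularity. We obtain an integer $c$, depending only on $S$, such that:
\begin{itemize}
\item[(i)] any product of symmetric powers of the $E'_j$ which descends to $S_\alpha$ is globally generated after twisting by a line bundle $\ge cK_{S_\alpha}$, and likewise for the $E''_j$ on $S'$ and a line bundle $\ge c\,\iota^*K_S$;
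\item[(ii)] $c\bigl(\frac\sigma2\sum\xi'_j+\frac\delta4K_{S_\alpha}\bigr)$ is very ample on the fiber product of the $\pp(E'_j)$ over $S_\alpha$.
\end{itemize}
By Corollary~\ref{degree}, the $V_m$ lie in a bounded family. After enlarging $c$, and for large $m$, we therefore also have:
\begin{itemize}
\item[(iii)] some nonzero $\gamma\in H^0(V_m,cK_S)$ lies in the conductor of $V_m^\nu\to V_m$, and $H^0(S,\mathcal E_m)\to H^0(V_m,\mathcal E_m)$ is surjective.
\end{itemize}

Let $a^0$ be the tuple with all entries $\sigma m/2$. By (ii), Lemma~\ref{hilb} and Proposition~\ref{small}(3), the sections of $\mathcal A_{a^0}(\frac{\delta m}4K_{S_\alpha})$ restrict to a space on $V_\alpha$ of dimension at least
\[
M=\frac{1-o(1)}{2^dN}\prod_j\frac{(\sigma m/2)^{r'_j-1+d_j}}{(r'_j-1+d_j)!}.
\]
By (i), the bundle $\mathcal A_{a-a^0}(\frac{\delta m}4K_{S_\alpha})$ has a section which is nonzero on $V_\alpha$. Multiplying by it gives a space $U_a$ of sections of $\mathcal A_a(\frac{\delta m}2K_{S_\alpha})$ on $V_\alpha$, with $\dim U_a\ge M$. Again by (i), we can choose sections of
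\[
\mathcal B_a\Bigl((\delta m-c)\iota^*K_S-\tfrac{\delta m}2p_\alpha^*K_{S_\alpha}\Bigr)
\]
which form a basis at the generic point of $V_m^\nu$. Multiply these sections by $U_a$ and by $\gamma$, and take the sum over $a$. By (iii), the resulting space lifts isomorphically to a subspace $U\subset H^0(S,\mathcal E_m)$. It is $\F$-rational on $V_m$ by construction, and $\dim U\ge M\sum_a\rk\mathcal B_a$.

Counting monomials, we have
\[
\sum_a\rk\mathcal B_a\ge(1-o(1))\prod_j\frac{(\sigma m/2)^{r''_j}}{N\,r''_j!},\qquad
\rk\mathcal E_m\sim\prod_j\frac{(\sigma m)^{r_j-1}}{(r_j-1)!}.
\]
Now $r_j\le N$, $(r_j-1)!\ge(r'_j-1)!\,r''_j!$ and $(r'_j-1+d_j)!\le(r'_j-1)!\,(2N)^{d_j}$. Hence
\[
\frac{\dim U}{\rk\mathcal E_m}\ge\frac{1-o(1)}{2^dN}\prod_j\frac1{4^NN}\Bigl(\frac{\sigma m}{2N}\Bigr)^{d_j}
\ge\frac{1-o(1)}{2^dN\,8^{9d}}\Bigl(\frac{Tm}2\Bigr)^d .
\]
By Proposition~\ref{var}, the left side is at most $3\cdot6^de^{9d+1}m^d$. Since $d\ge N\ge100$, this gives
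\[
T\le24\,(8e)^9\,(9N)^{1/d}<10^{14},
\]
a contradiction.
\end{proof}

We can now sum the costs.

\begin{thm}\label{cutall}
Let $Z$ be a center, let $S$ be a simple Shimura variety, and let $f\colon Z^\nu\to S$ be a morphism. Then $Z$ can be cut at cost $3Tf^*K_S$ to a center on which $f$ is constant.
\end{thm}
\begin{proof}
We use induction on $\dim S$. By Lemma~\ref{boundedtype} we may assume that $S$ is classical of size $N\ge100$. Cut $Z$ at cost $Tf^*K_S$ to a center $Z_1$ as in Proposition~\ref{key}. We may assume that $V'$ is not a point. By Lemma~\ref{hull}(1), the map $Z_1^\nu\to S$ lifts to the hull of $V'$. This gives maps $f_\alpha\colon Z_1^\nu\to S_\alpha$, and $\dim f_\alpha(Z_1^\nu)\le\dim V'_\alpha$ for a suitable lift.

We make the $f_\alpha$ constant one after another. If $c_\alpha\ge3/2$, then $\dim S_\alpha<\dim S$, and by induction the cost is
\[
3Tf_\alpha^*K_{S_\alpha}\le2Tc_\alpha f_\alpha^*K_{S_\alpha}.
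\]
If $c_\alpha<3/2$, then $S_\alpha$ is classical of size $N'>N/2$ and $\dim V'_\alpha<N<2N'$. By Lemma~\ref{lowdim} the cost is $10^4f_\alpha^*K_{S_\alpha}$, which obeys the same bound. By Lemma~\ref{hull}(3), these costs add up to at most $2Tf^*K_S$ on $Z_1^\nu$. Lemma~\ref{add} completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{second}]
The $\Q$-simple factors of $\G$ give a finite \'etale map $(f_\alpha)\colon X\to\prod S_\alpha$, with $K_X=\sum f_\alpha^*K_{S_\alpha}$. Start from $\Delta=0$ and $Z=X$, and apply Theorem~\ref{cutall} to each $f_\alpha$ in turn. By Lemma~\ref{add}, $X$ can be cut at cost $3TK_X$ to a center on which all the $f_\alpha$ are constant. This center is $\{x\}$. So we may take $\tau=3T+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{first}]
The group $\Gamma$ is residually finite and $\Omega$ is Stein, so $X$ has large algebraic fundamental group. By the main theorem of \cite{DC}, there is a finite \'etale cover $p\colon X'\to X$ on which all Seshadri constants of $K_{X'}$ exceed $2\dim X$. Then $aK_{X'}$ is very ample for every $a\ge2$.

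Put $k=\tau+2$ and let $x\in X$. Scale down the divisor of Theorem~\ref{second} slightly, and add a small power of the maximal ideal of $x$. The resulting multiplier ideal has $x$ as an isolated point of its cosupport. Pull it back to $X'$ and apply Nadel vanishing. We find that sections of $kK_{X'}$ take arbitrary values on $p^{-1}(x)$. So for every $x'\in X'$ there is $s_{x'}\in H^0(X',kK_{X'})$ which is nonzero at $x'$ and vanishes at all the other points of its fiber.

Let $m\ge2k+2$. Below, $g$ denotes a section of the very ample bundle $(m-2k)K_{X'}$, and $\Tr\colon H^0(X',mK_{X'})\to H^0(X,mK_X)$ is summation over the fibers. The section $s_{x'}^2g$ vanishes to second order at the other points of the fiber of $x'$. Thus the $1$-jet of $\Tr(s_{x'}^2g)$ at $p(x')$ is the $1$-jet of $s_{x'}^2g$ at $x'$, which is arbitrary. Hence $|mK_X|$ is base point free and separates tangent vectors.

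Finally, let $x\ne y$ be points of $X$, and choose $y'\in p^{-1}(y)$. If $s_{y'}$ vanishes on all of $p^{-1}(x)$, take $g$ with $g(y')\ne0$. Then $\Tr(s_{y'}^2g)$ vanishes at $x$ but not at $y$. Otherwise $s_{y'}(x')\ne0$ for some $x'\in p^{-1}(x)$. Take $g$ with $g(y')=0$ and $g(x')\ne0$. Then $\Tr(s_{x'}s_{y'}g)$ vanishes at $y$ but not at $x$. So $mK_X$ is very ample for all $m\ge2k+2=6T+8$.
\end{proof}

\begin{rem}
We have not optimized $m_0$, and our value is surely far from the truth. We also do not prove the theorem for all torsion free lattices. If $\Gamma$ is not neat, the factors $S_\alpha$ of a hull may be orbifolds, and Lemma~\ref{integral} no longer bounds their Segre numbers from below. Noncompact quotients are not treated here either.
\end{rem}

\end{document}
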